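\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Spectral oscillations of von Koch snowflakes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lapidus conjectured that the remainder in Weyl's law oscillates when the boundary of the domain is a self-similar set of lattice type. The model examples are the von Koch snowflakes, one for each contraction ratio $r\in(1/4,1/2)$. We prove the oscillation for all but finitely many $r$, and likewise for the heat trace and the heat content. We show that the Fourier coefficients of the periodic terms depend quasi-analytically on the ratio, and we evaluate them in the plane-filling limit. For the heat trace, the limits are non-zero because the Riemann zeta function has no zeros of real part one. The exceptional set is not located, so the individual ratio $r=1/3$ remains undecided.
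\end{abstract}

\maketitle

\section{Introduction}

Let $r\in(1/4,1/2)$. Starting from an equilateral triangle of side one, replace every side by four segments, each $r$ times as long. The first and last segments stay in the side and the middle two form an outward spike. Iterating produces the \emph{von Koch snowflake} $\Omega=\Omega_r$, a Jordan domain whose boundary has dimension
\[
  D=\frac{\log4}{\log(1/r)}\in(1,2).
\]
Let $\lambda_1\leq\lambda_2\leq\cdots$ be its Dirichlet eigenvalues, put $N(\lambda)=\#\{j\colon\lambda_j\leq\lambda\}$, and write $|\Omega|$ for the area. By a theorem of Lapidus~\cite{Lapidus1991}, the normalised Weyl remainder
\[
  \mathcal R(\lambda)=\lambda^{-D/2}\Bigl(\frac{|\Omega|}{4\pi}\lambda-N(\lambda)\Bigr)
\]
stays bounded as $\lambda\to\infty$. Does it converge?

Lapidus~\cite[Conjecture~3]{Lapidus1993} predicted that, for a self-similar boundary, the answer is decided by the contraction ratios. If they are integer powers of a single number, which is the \emph{lattice} case, the remainder should oscillate log-periodically. Every $\Omega_r$ is of this type. Self-similarity does produce a periodic function in the associated heat asymptotics, but it leaves open whether that function is constant. To our knowledge, constancy has not been ruled out for any value of $r$. We rule it out for all but finitely many.

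\subsection{Oscillation of the Weyl remainder}

\begin{theorem}\label{thm:main}
For all but finitely many $r\in(1/4,1/2)$, the snowflake $\Omega_r$ satisfies
\[
  \liminf_{\lambda\to\infty}\mathcal R(\lambda)<\limsup_{\lambda\to\infty}\mathcal R(\lambda).
\]
\end{theorem}

Our argument does not identify the exceptional ratios, if there are any. In particular, it does not decide the triadic case $r=1/3$. It also concerns only the oscillation in Lapidus's conjecture: we do not prove that $\mathcal R$ itself approaches a periodic function of $\log\lambda$.

\subsection{Heat trace and heat content}

Let $\Delta$ be the Dirichlet Laplacian of $\Omega$. The \emph{heat trace} and the \emph{heat content} are
\[
  Z(t)=\sum_je^{-\lambda_jt},\qquad H(t)=\int_\Omega e^{t\Delta}1.
\]
We treat them together. Throughout, $E$ denotes either of the two \emph{deficits}
\[
  E(t)=|\Omega|-4\pi tZ(t)\quad\text{(trace case)},\qquad
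  E(t)=|\Omega|-H(t)\quad\text{(content case)}.
\]
For a $1$-periodic function $P$, we write $\widehat P(k)=\int_0^1P(x)e^{-2\pi ikx}\dd x$.

\begin{theorem}\label{thm:heat}
In both cases, for every $r\in(1/4,1/2)$ there are $c>0$ and continuous $1$-periodic functions $P_r,Q_r$ such that, with $t=r^{2x}$,
\begin{equation}\label{eq:expansion}
  E(t)=t^{1-D/2}P_r(x)+tQ_r(x)+O(e^{-c/t})\qquad\text{as }t\downarrow0.
\end{equation}
For every integer $k\neq0$, the set of $r\in(1/4,1/2)$ with $\widehat P_r(k)=0$ is finite.
\end{theorem}

Expansions of the form \eqref{eq:expansion} go back to Fleckinger, Levitin and Vassiliev~\cite{FLV}. The new assertion is the second one. It also yields non-real poles of the spectral zeta function $\zeta_\Omega(s)=\sum_j\lambda_j^{-s}$.

\begin{corollary}\label{cor:poles}
The function $\zeta_{\Omega_r}$ extends meromorphically to $\bbC$. For each integer $k\neq0$ and all but finitely many $r$, it has a simple pole at $D/2+\pi ik/\log(1/r)$. For all but countably many $r$, it has poles at all of these points.
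\end{corollary}

\subsection{Amplitudes near the plane-filling limit}

As $r\uparrow1/2$, the dimension tends to two and we can compute the size of each Fourier mode. Let $\rho$ be the range, that is, the maximum minus the minimum, of a standard one-dimensional Brownian bridge on $[0,1]$ in the trace case. In the content case, let $\rho$ be the range of standard one-dimensional Brownian motion on $[0,1]$.

\begin{theorem}\label{thm:amplitude}
Let $k\neq0$ be an integer and put $s=2\pi ik/\log2$. Then
\[
  \lim_{r\uparrow1/2}\frac{|\widehat P_r(k)|}{1-2r}
  =\frac{3\,|\bbE\rho^s|}{4\pi|k|\,|(s+1)(s+2)|}>0.
\]
\end{theorem}

\subsection{Related literature}

Berry~\cite{Berry} proposed that the order of the Weyl remainder is governed by the dimension of the boundary, and Brossard and Carmona~\cite{BrossardCarmona} showed that Hausdorff dimension is not the right notion. On the line, the remainder is tied to the Riemann zeta function and its oscillations are well understood; see Lapidus and Pomerance~\cite{LapidusPomerance} and the monograph~\cite{LvF}. In higher dimensions, oscillating remainders were exhibited by Fleckinger-Pell\'e and Vassiliev~\cite{FV} and by Levitin and Vassiliev~\cite{LV}. Their examples are built from disjoint scaled copies of a simple domain. Connecting such pieces through very small openings is an idea found in \cite{BrossardCarmona,FV}. We use a comparison of this kind, but in a snowflake the openings have the same relative size at every level.

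For the triadic snowflake, Fleckinger, Levitin and Vassiliev~\cite{FLV} obtained heat asymptotics with periodic coefficients and an exponentially small error, and studied them numerically. Other snowflake domains were treated by van den Berg and den Hollander~\cite{vdBdH} and van den Berg~\cite{vdB}. More recently, Park and Xiao~\cite{ParkXiao} studied the heat content of stable processes on fractal drums, and Hu and Xi~\cite{HuXi} studied Kuznecov sums for lattice and non-lattice boundaries.

The geometric part of Lapidus's conjecture concerns the volume of small neighbourhoods of a self-similar set. Gatzouras~\cite{Gatzouras} proved convergence in the non-lattice case. In the lattice case, oscillation was proved by Kombrink and Winter~\cite{KW} on the line, and by Kombrink, Pearse and Winter~\cite{KPW} for sets of non-integer dimension with a piecewise polynomial tube function. These proofs rely on explicit volume formulae, which have no counterpart for the spectrum of a snowflake.

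Two devices used below also appear in Troscheit's work on correlation integrals~\cite[Lemma~4.1 and Theorem~1.4]{Troscheit}. One is to smooth a periodic profile by a kernel whose Fourier multipliers are values of the Gamma function. The other is to obtain a finite exceptional set from regularity in a parameter together with a degenerate limit. The regularity there is real analyticity, whereas our estimates give a Denjoy--Carleman class.

\subsection{Proof strategy and organisation}

In Section~\ref{sec:setup}, we write both deficits as the expected area of the set of translates of a Brownian path that leave $\Omega$. For a small path this area obeys an exact linear recursion. We prove it in Section~\ref{sec:recursion} and deduce \eqref{eq:expansion}, locally uniformly in $r$. Consequently, the resolvent at spectral parameters of size $r^{-2n}$ determines $\widehat P_r(k)$ up to an error $\exp(-c2^n)$.

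In Section~\ref{sec:quasi}, we continue these resolvents to complex values of the parameter. The continuation exists on discs of radius about $1/n$. These discs shrink slowly enough, compared with the error, to give quasi-analyticity. Hence each Fourier coefficient either vanishes identically or has isolated zeros.

In Section~\ref{sec:thin}, we exclude the first alternative by proving Theorem~\ref{thm:amplitude}. For $r$ near $1/2$, the snowflake consists of thin triangles, and we show that Brownian paths rarely pass from one triangle to another and survive. Section~\ref{sec:conclusion} assembles the remaining proofs.

\section{Snowflakes and Brownian paths}\label{sec:setup}

We identify $\R^2$ with $\bbC$ and use the angle of the spike as the parameter. For $\theta\in\Theta=(-\pi/3,\pi/2)$, put $r=r(\theta)=1/(2+2\cos\theta)\in[1/4,1/2)$ and
\[
  S_1\zeta=r\zeta,\quad S_2\zeta=r+re^{i\theta}\zeta,\quad
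  S_3\zeta=1-r+re^{-i\theta}(\zeta-1),\quad S_4\zeta=1+r(\zeta-1).
\]
Let $T$ be the closed triangle with vertices $0$, $1$ and $1/2+ir\sin\theta$. Its base angles are $|\theta|/2$. The triangles $S_iT$ lie in $T$, consecutive ones share one point, and the others are disjoint. Hence the attractor $K\subset T$ of these maps is a simple arc from $0$ to $1$.

Let $G_1,G_2,G_3$ be the orientation-preserving isometries taking $[0,1]$ to the sides of the initial triangle, traversed clockwise. The sets $G_aT$ meet only at the vertices of that triangle, so $\bigcup_aG_aK$ is a Jordan curve, oriented clockwise. We write $\Omega_\theta$ for its interior. The snowflakes of the introduction correspond to $0<\theta<\pi/2$. The remaining values make $\theta=0$ an interior parameter.

A \emph{word} of level $|w|=n\geq0$ is a sequence $w=ai_1\cdots i_n$ with $a\in\{1,2,3\}$ and $i_j\in\{1,\ldots,4\}$. Put $S_w=G_aS_{i_1}\cdots S_{i_n}$ and call $K_w=S_wK$ a \emph{cell}. The cells of each level form a cyclic chain. Since $S_1$ and $S_4$ are homotheties, a word $w$ and its successor $w'$ in the chain satisfy
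\begin{equation}\label{eq:turn}
  S_w^{-1}S_{w'}\zeta=1+e^{i\varphi}\zeta,\qquad\varphi\in\{\theta,-2\theta,-2\pi/3\}.
\end{equation}
Which of the three angles occurs depends only on the words.

In Sections~\ref{sec:setup}--\ref{sec:quasi}, all constants are uniform for parameters in a compact subset of $\Theta$.

\begin{lemma}\label{lem:separation}
There is $c_*\in(0,1)$ such that disjoint cells of level $n$ are at distance at least $c_*r^n$.
\end{lemma}

\begin{proof}
Let $m<n$ be the last level at which the ancestors of the two cells are equal or consecutive. Their ancestors of level $m+1$ are disjoint. By \eqref{eq:turn}, this pair is similar to a pair of disjoint cells of level at most two. There are finitely many such pairs, and their distances are positive and continuous in $\theta$.
\end{proof}

A local symmetry of the boundary is also a local symmetry of the domain. We write $\langle B\rangle_\delta$ for the open $\delta$-neighbourhood of a set $B$.

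\begin{lemma}\label{lem:sides}
Let $g$ be an orientation-preserving similarity of ratio $q$ that maps an open subarc $\gamma$ of $\partial\Omega$ onto a subarc of $\partial\Omega$, preserving its direction. Let $B\subset\gamma$ be a compact arc. If $0<\delta\leq\dist(B,\partial\Omega\setminus\gamma)$ and $q\delta\leq\dist(gB,\partial\Omega\setminus g\gamma)$, then $\Omega$ and $g^{-1}\Omega$ agree in $\langle B\rangle_\delta$.
\end{lemma}

\begin{proof}
The Jordan curves $\partial\Omega$ and $g^{-1}\partial\Omega$ share the directed arc $\gamma$, and their remaining parts miss the connected set $\langle B\rangle_\delta$. The difference of their winding numbers is therefore constant on $\langle B\rangle_\delta\setminus\gamma$. Each winding number takes exactly the values $0$ and $-1$ there, so the constant is zero.
\end{proof}

Let $X\colon[0,1]\to\R^2$ be a continuous path with $X(0)=0$ whose image has zero area, and put $\|X\|=\max|X|$. For a Borel set $B\subset\partial\Omega$, consider the area of the set of $x\in\Omega$ for which the path $x+e^{i\alpha}X$ leaves $\Omega$, and first does so at a point of $B$. Let $\nu_X(B)$ be the average of this area over $\alpha\in[0,2\pi]$. Then $\nu_X$ is a measure on $\partial\Omega$. It has no atoms, because the image of $X$ has zero area. We denote its total mass by $V(X)\leq|\Omega|$.

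Now let $X$ be $\sqrt2$ times a standard planar Brownian bridge in the trace case, and $\sqrt2$ times a standard planar Brownian motion in the content case. By the Brownian representation of the Dirichlet heat kernel, $\int_\Omega\bbP(x+\sqrt tX\subset\Omega)\dd x$ equals $4\pi tZ(t)$ and $H(t)$, respectively. Rotation invariance gives, in both cases,
\begin{equation}\label{eq:brownian}
  E(t)=\bbE\,\bigl|\{x\in\Omega\colon x+\sqrt tX\not\subset\Omega\}\bigr|=\bbE V(\sqrt tX).
\end{equation}

\section{An exact recursion}\label{sec:recursion}

\begin{lemma}\label{lem:recursion}
There is $\delta>0$ such that every path $X$ as above with $\|X\|<\delta$ satisfies
\[
  V(r^2X)-5r^2V(rX)+4r^4V(X)=0.
\]
\end{lemma}

\begin{proof}
A translate of $X$ stays within $2\|X\|$ of its exit point. In the setting of Lemma~\ref{lem:sides}, we therefore have
\begin{equation}\label{eq:covariance}
  \nu_{qX}(gB')=q^2\nu_X(B')\qquad\text{for Borel sets }B'\subset B,
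\end{equation}
once $\|X\|$ is small enough. We use this for finitely many triples $(g,\gamma,B)$. The distances in Lemma~\ref{lem:sides} are then continuous in $\theta$, so the threshold for $\|X\|$ is locally uniform.

For a word $w$ of level zero or one, put
\[
  v_w(X)=\nu_{rX}(K_w)-r^2\nu_X(K_w).
\]
If $w'$ follows $w$, the homothety of ratio $r$ about their common endpoint maps $K_w\cup K_{w'}$ onto $K_{w4}\cup K_{w'1}$. Apply \eqref{eq:covariance} with $\gamma$ the interior of the first arc and $B$ the second arc. Doing so at both ends of $K_w$ gives $\nu_{rX}(K_{w44})=r^2\nu_X(K_{w4})$ and $\nu_{rX}(K_{w11})=r^2\nu_X(K_{w1})$. Hence
\[
  v_w(X)=\nu_{rX}\bigl(K_w\setminus(K_{w11}\cup K_{w44})\bigr)
  -r^2\nu_X\bigl(K_w\setminus(K_{w1}\cup K_{w4})\bigr).
\]
Both sets lie in a compact subarc of the interior of $K_w$. For $|w|=0$, we can thus apply \eqref{eq:covariance} to $g=S_{wi}S_w^{-1}$, which gives $v_{wi}(rX)=r^2v_w(X)$. Summing over the twelve words of level one yields
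\[
  V(r^2X)-r^2V(rX)=4r^2\bigl(V(rX)-r^2V(X)\bigr).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:expansion}
For $\theta\in\Theta$, there are continuous $1$-periodic functions $P_\theta,Q_\theta$ such that, for all $t=r^{2x}>0$,
\[
  \bigl|E(t)-t^{1-D/2}P_\theta(x)-tQ_\theta(x)\bigr|\leq C(1+t)e^{-c/t}.
\]
\end{proposition}

\begin{proof}
Put $F(x)=r^{-2x}E(r^{2x})$. Since $\bbP(\sqrt t\|X\|\geq\delta)\leq Ce^{-c/t}$, Lemma~\ref{lem:recursion} and \eqref{eq:brownian} give, after decreasing $c$,
\[
  |F(x+2)-5F(x+1)+4F(x)|\leq C\exp(-cr^{-2x}),\qquad x\geq0.
\]
Write $F(x)=4^xa(x)+b(x)$, where
\[
  a(x)=\tfrac13\,4^{-x}\bigl(F(x+1)-F(x)\bigr),\qquad b(x)=\tfrac13\bigl(4F(x)-F(x+1)\bigr).
\]
Both $a(x+1)-a(x)$ and $b(x+1)-b(x)$ are $O(\exp(-cr^{-2x}))$. Thus $P_\theta(x)=\lim_na(x+n)$ and $Q_\theta(x)=\lim_nb(x+n)$ exist and are continuous, $1$-periodic and bounded by $C$. For $x\geq0$, they differ from $a$ and $b$ by $O(\exp(-cr^{-2x}))$. As $4^x=t^{-D/2}$, this proves the claim for $t\leq1$. For $t\geq1$, every term is $O(t)$.
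\end{proof}

\section{Quasi-analytic dependence on the angle}\label{sec:quasi}

\subsection{A holomorphic change of variables}

Fix $\theta_0$ in a compact subset of $\Theta$. In this subsection and the next, we write $\Omega=\Omega_{\theta_0}$, $r_0=r(\theta_0)$, $d(x)=\dist(x,\partial\Omega)$ and $\eta=|\theta-\theta_0|$. Cells refer to the parameter $\theta_0$.

\begin{lemma}\label{lem:deformation}
There are $\eta_0>0$ and smooth maps $\Phi_\theta\colon\Omega\to\bbC^2$, holomorphic in $\theta\in\bbC$ for $\eta<\eta_0$, with the following properties. For real $\theta$, the map $\Phi_\theta$ is a diffeomorphism of $\Omega$ onto $\Omega_\theta\subset\R^2$. For complex $\theta$, the functions
\[
  J_\theta=\det\Phi_\theta',\qquad A_\theta=J_\theta\,\bigl((\Phi_\theta')^{\mathsf T}\Phi_\theta'\bigr)^{-1},
\]
where $\Phi_\theta'$ is the Jacobian matrix, satisfy
\begin{equation}\label{eq:coefficients}
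  \|A_\theta-\Id\|\leq C\eta,\qquad|\log J_\theta|\leq C\eta\bigl(1+\log^+(1/d)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We use a Whitney extension. Put $\kappa=c_*/2$ and
\[
  O_w=\{x\in\Omega\colon\dist(x,K_w)<\kappa r_0^{|w|},\ d(x)>\kappa r_0^{|w|+3}\},
  \qquad O_*=\{x\in\Omega\colon d(x)>\kappa r_0^2\},
\]
with the convention $|*|=0$. If $\kappa r_0^{n+2}<d(x)\leq\kappa r_0^{n+1}$, then $B(x,\kappa r_0^{n+3})\subset O_w$ for some $w$ of level $n$. If $d(x)>\kappa r_0$, then $B(x,\kappa r_0^2)\subset O_*$.

The set $O_*$ meets $O_w$ only if $|w|\leq1$. Suppose that $O_w$ meets $O_{w'}$, where $w,w'$ are words with $|w|\leq|w'|$. Then $|w'|\leq|w|+2$. By Lemma~\ref{lem:separation}, the ancestor of $w'$ of level $|w|$ is $w$ or one of its two neighbours. The cover therefore has bounded overlap, and there is a subordinate smooth partition of unity $(\chi_w)$ with $|\nabla\chi_w|\leq Cr_0^{-|w|}$. Moreover, by \eqref{eq:turn}, the map $(S_w^\theta)^{-1}S_{w'}^\theta$ for such a pair belongs to a fixed finite list of affine maps depending analytically on $\theta$.

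We regard $S_w^\theta$ as an affine map of $\R^2$ and continue its coefficients to complex $\theta$. This gives an affine map of $\bbC^2$ whose linear part is $r(\theta)^{|w|}$ times a complex orthogonal matrix of determinant one. Define
\[
  T_w=S_w^\theta(S_w^{\theta_0})^{-1},\qquad T_*=\Id,\qquad\Phi_\theta=\sum_w\chi_wT_w.
\]
For words $w,w'$ with $O_w\cap O_{w'}\neq\varnothing$, we have
\[
  T_w^{-1}T_{w'}=S_w^{\theta_0}\bigl[(S_w^\theta)^{-1}S_{w'}^\theta\bigr](S_{w'}^{\theta_0})^{-1}.
\]
The coefficients of the map in brackets are within $C\eta$ of their values at $\theta_0$. Hence, on $O_w\cap O_{w'}$, the map $T_w^{-1}T_{w'}-\Id$ has size $O(\eta r_0^{|w|})$ and derivative $O(\eta)$. The same bounds are immediate if one index is $*$. Differentiating
\[
  T_w^{-1}\Phi_\theta=\Id+\sum_{w'}\chi_{w'}\,(T_w^{-1}T_{w'}-\Id)
\]
now gives $\Phi_\theta'=T_w'(\Id+L)$ on $O_w$, with $\|L\|\leq C\eta$. The orthogonal factor of $T_w'$ cancels from both $J_\theta$ and $A_\theta$, leaving
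\[
  J_\theta=\bigl(r(\theta)/r_0\bigr)^{2|w|}\det(\Id+L),\qquad
  A_\theta=\det(\Id+L)\bigl((\Id+L)^{\mathsf T}(\Id+L)\bigr)^{-1}.
\]
Since $|w|\leq\log_2^+(1/d)$ on $O_w$, this proves \eqref{eq:coefficients} for small $\eta_0$.

Let $\theta$ be real. Then $\Phi_\theta$ is an orientation-preserving local diffeomorphism. It maps $O_w$ to within $Cr(\theta)^{|w|}$ of the cell of $\partial\Omega_\theta$ labelled $w$. It therefore extends continuously to $\overline\Omega$ by the homeomorphism $\partial\Omega\to\partial\Omega_\theta$ that matches cells. By degree, each point of $\Omega_\theta$ has exactly one preimage and no exterior point has any. Since $\Phi_\theta(\Omega)$ is open, it also misses $\partial\Omega_\theta$.
\end{proof}

\subsection{Continuation of the resolvent}

For complex $\theta$, the argument of $J_\theta$ is in general unbounded. We therefore continue the resolvent rather than the heat semigroup. For $z>0$, put
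\[
  Y_\theta(z)=z^2\int_0^\infty e^{-zt}E(t)\dd t,
\]
where $E$ is the deficit of $\Omega_\theta$. With $R=(z-\Delta)^{-1}$ on $\Omega_\theta$, we have
\begin{equation}\label{eq:resolvent}
  Y_\theta(z)=z|\Omega_\theta|-4\pi z^2\Tr R^2
  \qquad\text{or}\qquad
  Y_\theta(z)=z|\Omega_\theta|-z^2\int_{\Omega_\theta}R1
\end{equation}
in the trace and content cases, respectively.

We use Ancona's Hardy inequality~\cite{Ancona}: on a bounded simply connected planar domain,
\begin{equation}\label{eq:hardy}
  \int_\Omega\frac{|u|^2}{d^2}\leq16\int_\Omega|\nabla u|^2,\qquad u\in H_0^1(\Omega).
\end{equation}

\begin{proposition}\label{prop:continuation}
There are $c_0,C>0$ such that, for every $n\geq1$ and $x\in[0,n+2]$, the function $\theta\mapsto Y_\theta(r(\theta)^{-2x})$ extends holomorphically to the disc $|\theta-\theta_0|<c_0/n$, with modulus at most $C^n$.
\end{proposition}

\begin{proof}
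Put $z=r(\theta)^{-2x}$ and $z_0=r_0^{-2x}\geq1$. Equip $H_0^1(\Omega)$ with the inner product
\[
  \langle u,v\rangle=\int_\Omega\nabla u\cdot\nabla\bar v+z_0u\bar v,
\]
and define operators $\mathbf B_\theta$ and $\mathbf M_\theta$ on this space by
\[
  \langle\mathbf B_\theta u,v\rangle=\int_\Omega A_\theta\nabla u\cdot\nabla\bar v+zJ_\theta u\bar v,
  \qquad
  \langle\mathbf M_\theta u,v\rangle=\int_\Omega J_\theta u\bar v.
\]

Let $h=\log^+(1/(d\sqrt{z_0}))$. Since $\log z_0\leq Cn$ and $\eta<c_0/n$, the bound \eqref{eq:coefficients} gives
\[
  |\log(zJ_\theta/z_0)|\leq C\eta(n+h)\leq Cc_0(1+h).
\]
For small $c_0$, it follows that
\[
  |zJ_\theta-z_0|\leq Cc_0z_0e^{2h}\leq Cc_0(z_0+d^{-2}).
\]
Together with \eqref{eq:coefficients} and \eqref{eq:hardy}, this yields $\|\mathbf B_\theta-\Id\|\leq Cc_0\leq1/2$. The family $\mathbf B_\theta$ is holomorphic by dominated convergence. Hence $\mathbf B_\theta^{-1}$ is holomorphic, with norm at most two.

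The set $\{d<r_0^m\}$ has area at most $C(4r_0^2)^m$, and $4r_0^2<1$. Thus a small negative power of $d$ lies in $L^2(\Omega)$. By \eqref{eq:coefficients}, after decreasing $c_0$, the map $\theta\mapsto J_\theta$ is holomorphic into $L^2(\Omega)$ and $\|J_\theta\|_2\leq C$.

Let $G$ be the kernel of $(z_0-\Delta)^{-1}$ on $\Omega$. It is non-negative and dominated by the corresponding kernel on $\R^2$, so $\int G(y,y')^2\dd y'\leq1/(4\pi z_0)$. Expanding in Dirichlet eigenfunctions and applying Schur's test, first for bounded weights and then by density, gives
\[
  \|\mathbf M_\theta\|_{\mathrm{HS}}^2
  =\iint J_\theta(y)\overline{J_\theta(y')}\,G(y,y')^2\dd y\dd y'
  \leq\|J_\theta\|_2^2.
\]
Thus $\mathbf M_\theta$ is holomorphic and bounded in Hilbert--Schmidt norm. Likewise, the vector $j_\theta$ defined by $\langle j_\theta,v\rangle=\int J_\theta\bar v$ is holomorphic and bounded. Consequently,
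\[
  \int_\Omega J_\theta,\qquad\Tr\bigl((\mathbf B_\theta^{-1}\mathbf M_\theta)^2\bigr),\qquad
  \int_\Omega J_\theta\,\mathbf B_\theta^{-1}j_\theta
\]
are holomorphic on the disc and bounded by $C$.

For real $\theta$, composition with $\Phi_\theta$ matches test functions and changes Dirichlet integrals by a bounded factor. It is therefore an isomorphism $H_0^1(\Omega_\theta)\to H_0^1(\Omega)$, and it conjugates $R$ to $\mathbf B_\theta^{-1}\mathbf M_\theta$. The three quantities above then equal $|\Omega_\theta|$, $\Tr R^2$ and $\int R1$. Since $|z|\leq C^n$, the claim follows from \eqref{eq:resolvent}.
\end{proof}

\subsection{Zeros of the Fourier coefficients}

We need the following case of the Denjoy--Carleman theorem~\cite[Theorem~1.3.8]{Hormander}. Suppose that a smooth function $g$ on an interval satisfies
\begin{equation}\label{eq:denjoy}
  |g^{(m)}|\leq C^{m+1}m!\,\bigl(\log(m+2)\bigr)^m,\qquad m\geq0.
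\end{equation}
If $g$ and all its derivatives vanish at one point, then $g$ vanishes identically.

\begin{theorem}\label{thm:dichotomy}
For every $k\in\Z$, either $\widehat P_\theta(k)=0$ for all $\theta\in\Theta$, or the zeros of $\theta\mapsto\widehat P_\theta(k)$ have no accumulation point in $\Theta$.
\end{theorem}

\begin{proof}
For $z\geq1$, we have $z^2\int_0^\infty(1+t)e^{-zt-c/t}\dd t\leq Ce^{-c'\sqrt z}$. Taking Laplace transforms in Proposition~\ref{prop:expansion} and using $r<1/2$, we obtain
\[
  Y_\theta(r^{-2x})=4^xP^*(x)+Q^*(x)+O\bigl(\exp(-c2^x)\bigr),\qquad x\geq0,
\]
where $Q^*$ is $1$-periodic and
\[
  P^*(x)=\int_0^\infty e^{-u}u^{1-D/2}P_\theta\Bigl(x+\frac{\log u}{2\log r}\Bigr)\dd u.
\]
The $k$-th Fourier coefficient of $P^*$ is
\[
  g(\theta)=\Gamma\Bigl(2-\frac D2+\frac{\pi ik}{\log r}\Bigr)\widehat P_\theta(k).
\]
The Gamma factor is finite and non-zero, so it suffices to study the zeros of $g$. Put
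\[
  g_n(\theta)=\frac13\int_n^{n+1}4^{-x}\bigl(Y_\theta(r^{-2x-2})-Y_\theta(r^{-2x})\bigr)e^{-2\pi ikx}\dd x.
\]
The difference removes $Q^*$, so $|g-g_n|\leq C\exp(-c2^n)$ for real $\theta$.

Fix $\theta_0$ in a compact subinterval of $\Theta$. By Proposition~\ref{prop:continuation}, the function $g_{n+1}-g_n$ is holomorphic and bounded by $C^n$ on the disc of radius $c_0/(n+1)$ about $\theta_0$. On the real diameter, it is at most $C\exp(-c2^n)$. The two-constants theorem, applied in each half-disc, bounds it by $C\exp(-c'2^n)$ on the concentric disc of half the radius. Cauchy's estimates show that $g=g_1+\sum_n(g_{n+1}-g_n)$ is smooth, with
\[
  |g^{(m)}(\theta_0)|\leq C^{m+1}m!\sum_{n\geq1}n^m\exp(-c'2^n).
\]
If $C_1$ is large and $n>C_1\log(m+2)$, then $n^m\leq\exp(c'2^{n-1})$. The sum is therefore at most $C(C_1\log(m+2))^m$. This proves \eqref{eq:denjoy} on every compact subinterval of $\Theta$. At an accumulation point of zeros, $g$ and all its derivatives vanish, and then $g$ vanishes on all of $\Theta$.
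\end{proof}

\section{The plane-filling limit}\label{sec:thin}

In this section, $\pi/3\leq\theta<\pi/2$, so that $1/3\leq r<1/2$. We put $\eps=1-2r$ and $d=\dist(\cdot,\partial\Omega)$, where $\Omega=\Omega_\theta$. All constants are now absolute.

Let $U$ be the open triangle with vertices $r$, $1-r$ and $1/2+ir\sin\theta$. Its base has length $\eps$, and $|U|\sim\eps/4$ as $\eps\to0$. By the construction in the introduction, $\Omega$ is the disjoint union of the following sets:
\begin{itemize}
\item the \emph{tiles}, namely the open initial triangle $U_*$ and the triangles $U_w=S_wU$;
\item the \emph{gates} $I_w=S_w((r,1-r))$, which are the bases of the $U_w$.
\end{itemize}
Every point of $[0,1]$ is within $\eps/2$ of $K$. Every point of $\overline U$ is within $\eps/2$ of one of the sides $S_2[0,1]$ and $S_3[0,1]$. Hence
\begin{equation}\label{eq:thin}
  d\leq\eps r^{|w|}\qquad\text{on }\overline{U_w}.
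\end{equation}

Let $\Omega'$ be the union of the tiles and $I=\Omega\setminus\Omega'$ the union of the gates. We define the deficit $E_W$ of any bounded open set $W$ by the first expression in \eqref{eq:brownian}. A path contained in $\Omega'$ lies in a single tile, so
\begin{equation}\label{eq:spray}
  E_{\Omega'}(t)=E_{U_*}(t)+3\sum_{n\geq0}(4r^2)^nE_U(r^{-2n}t).
\end{equation}

\subsection{Closing the gates}

When $\sqrt t$ is comparable to $\eps r^N$, the oscillation of \eqref{eq:spray} will be of order $\eps(4r^2)^N$. We first show that the gates contribute less.

\begin{lemma}\label{lem:gates}
There are $C,\beta>0$ such that, for all integers $N\geq0$ and all $t$ with $\eps r^{N+1}\leq\sqrt t\leq\eps r^N$,
\[
  0\leq E_{\Omega'}(t)-E(t)\leq C\eps^{1+\beta}(4r^2)^N.
\]
\end{lemma}

\begin{proof}
Put $\ell=\sqrt t$. Let $\mu$ be the measure on paths $u\mapsto x+\ell X(u/t)$, $0\leq u\leq t$, with $x$ distributed according to area. Then $E_{\Omega'}(t)-E(t)$ is the $\mu$-measure of the paths that stay in $\Omega$ and meet $I$.

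The measure $\mu$ is invariant under time reversal. At the cost of a factor two, we may therefore assume that the path meets $I$ by time $t/2$. Up to time $3t/4$, a planar bridge of duration $t$ has density at most four with respect to Brownian motion. In both cases, it thus suffices to consider Brownian motion with generator $\Delta$, started from Lebesgue measure.

Let $\mathcal S$ be the set of closed squares in a grid of side $\ell$ that meet $I$. By scaling, the paths that hit a given square by time $t/2$ have measure at most $C\ell^2$. The strong Markov property gives
\begin{equation}\label{eq:squares}
  E_{\Omega'}(t)-E(t)\leq C\ell^2\sum_{S\in\mathcal S}\sup_{y\in S\cap I}q(y),
\end{equation}
where $q(y)$ is the probability that Brownian motion from $y$ stays in $\Omega$ for time $t/4$.

We record two survival estimates. With a positive probability independent of $a$, Brownian motion from $y$ makes a closed loop around $\overline{B(y,a)}$ before time $a^2$ and before leaving $B(y,2a)$. If $d(y)\leq a$, this loop leaves $\Omega$, since the complement of $\Omega$ is connected and unbounded. Repeating the trial with the radii $a=3^jd(y)$, $j\geq0$, shows that
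\begin{equation}\label{eq:near}
  q(y)\leq C\bigl(d(y)/\ell\bigr)^\gamma
\end{equation}
for some $\gamma>0$. Repeating it with a fixed radius $a$ shows that
\begin{equation}\label{eq:confined}
  \bbP_y\bigl(\text{the path stays in }\Omega\cap\{d\leq a\}\text{ for time }t/4\bigr)\leq Ce^{-c\ell^2/a^2}.
\end{equation}

Fix an integer $m\geq0$. Since $4r\geq4/3$, the number of squares that meet a gate of level at most $N+m$ is at most
\[
  C\sum_{n\leq N+m}4^n\bigl(1+\eps r^n/\ell\bigr)\leq C4^{N+m}.
\]
These squares contribute at most $C4^m\eps^2(4r^2)^N$ to \eqref{eq:squares}. For every other square $S$, \eqref{eq:thin} and \eqref{eq:near} give
\begin{equation}\label{eq:smallgate}
  q\leq C2^{-\gamma m}\qquad\text{on }S\cap I.
\end{equation}

We also need decay away from the wide tiles. Let $W_j$ be the union of the boundaries of $U_*$ and of the tiles of level at most $N+j$. Let $j(S)$ be the least $j\geq0$ with $\dist(S,W_j)\leq2^j\ell$. The number of squares with $j(S)=j$ is at most
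\begin{equation}\label{eq:count}
  C4^j\sum_{n\leq N+j}4^n\bigl(1+r^n/\ell\bigr)\leq C16^j4^N/\eps.
\end{equation}
Suppose that $j(S)=j+1\geq1$ and $y\in S\cap I$. As $y$ lies in no tile, it is at distance more than $2^j\ell$ from $U_*$ and from all tiles of level at most $N+j$. By \eqref{eq:thin}, a path from $y$ that stays in $\Omega$ either leaves $B(y,2^j\ell)$ or stays in $\{d\leq2^{-j}\ell\}$. The Gaussian tail bound and \eqref{eq:confined} give
\[
  q\leq C\exp(-c4^{j(S)})\qquad\text{on }S\cap I,
\]
and this is trivial when $j(S)=0$.

Take the geometric mean of the last bound and \eqref{eq:smallgate}, and sum using \eqref{eq:count}. Altogether,
\[
  E_{\Omega'}(t)-E(t)\leq C\eps(4r^2)^N\bigl(4^m\eps+2^{-\gamma m/2}\bigr).
\]
Choosing $m$ with $4^m$ comparable to $\eps^{-1/2}$ completes the proof.
\end{proof}

\subsection{A thin triangle}

Write $X=(X_1,X_2)$, and let $\rho_0=\max X_1-\min X_1$, which has the law of $\sqrt2\rho$. Define
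\[
  f(\sigma)=1-\bbE(1-\sigma\rho_0)_+^2,\qquad
  f_\eps(\sigma)=\frac{E_U(\eps^2\sigma^2)}{|U|},\qquad\sigma>0.
\]

\begin{lemma}\label{lem:triangle}
For all $\sigma>0$,
\[
  |f_\eps(\sigma)-f(\sigma)|\leq C\eps\sigma,\qquad
  f_\eps(\sigma)\leq C\sigma,\qquad1-f_\eps(\sigma)\leq C/\sigma.
\]
\end{lemma}

\begin{proof}
Translating and rescaling the two coordinates turns $U$ into the triangle $\{v>0,\ |u|<(1-v)/2\}$. It turns the path $\eps\sigma X$ into $\sigma(X_1,bX_2)$, where $b=\eps/(r\sin\theta)\leq C\eps$. The starting points for which this path stays in the triangle are described by three linear inequalities. They form a homothetic triangle of ratio $(1-\sigma\rho_\eps)_+$, where
\[
  \rho_\eps=\max(X_1+bX_2/2)+\max(-X_1+bX_2/2)-b\min X_2.
\]
Hence $f_\eps(\sigma)=1-\bbE(1-\sigma\rho_\eps)_+^2$. Since $\rho_0\leq\rho_\eps\leq\rho_0+2b\|X\|$, the first two bounds follow. The third follows from
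\[
  1-f_\eps(\sigma)\leq\bbP(\rho_0<1/\sigma)\leq\bbP\bigl(|X_1(1/2)|<1/\sigma\bigr).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:mellin}
In both cases, $\bbE\rho^s\neq0$ for every purely imaginary $s\neq0$.
\end{lemma}

\begin{proof}
For the range of the Brownian bridge,
\[
  \bbE\rho^s=2(\pi/2)^{s/2}\xi(s),\qquad
  \xi(s)=\tfrac12s(s-1)\pi^{-s/2}\Gamma(s/2)\zeta(s),
\]
for all $s\in\bbC$; see Biane, Pitman and Yor~\cite[Section~1]{BPY}. We have $\xi(s)=\xi(1-s)$, which is non-zero because $\zeta$ has no zeros of real part one.

The range of Brownian motion has density $8\sum_{j\geq1}(-1)^{j-1}j^2\phi(ju)$ at $u>0$, where $\phi$ is the standard normal density; see Feller~\cite{Feller}. Termwise integration for $\operatorname{Re}s>2$ gives
\[
  \bbE\rho^s=\frac{4}{\sqrt\pi}\,2^{s/2}\,\Gamma\Bigl(\frac{s+1}2\Bigr)(1-2^{2-s})\,\zeta(s-1).
\]
By analytic continuation and continuity, this holds for $\operatorname{Re}s\geq0$. When $\operatorname{Re}s=0$, we have $|2^{2-s}|=4$, and $\zeta(s-1)\neq0$ by the functional equation and the Euler product.
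\end{proof}

\subsection{The limiting amplitudes}

\begin{proof}[Proof of Theorem~\ref{thm:amplitude}]
Define $x_0$ by $r^{x_0}=\eps$, and put $p(y)=\eps^{2-D}P_\theta(x_0+y)$. Since $r^{2-D}=4r^2$, Proposition~\ref{prop:expansion} gives, for each fixed $\theta$,
\[
  (4r^2)^yp(y)=\lim_{N\to\infty}(4r^2)^{-N}E\bigl(\eps^2r^{2(N+y)}\bigr),\qquad0\leq y\leq1.
\]
Subtract the same identity at $y=0$, and use Lemma~\ref{lem:gates} and \eqref{eq:spray} with $j=n-N$. The initial triangle disappears in the limit, because $E_{U_*}(t)\leq C\sqrt t$ and $4r>1$. We obtain
\[
  (4r^2)^yp(y)-p(0)=3|U|\sum_{j\in\Z}(4r^2)^j\bigl(f_\eps(r^{y-j})-f_\eps(r^{-j})\bigr)+O(\eps^{1+\beta}).
\]
By Lemma~\ref{lem:triangle}, the $j$-th term is $O((4/3)^j)$ for $j<0$ and $O(2^{-j})$ for $j\geq0$. Dominated convergence now gives, uniformly in $y\in[0,1]$ as $\eps\to0$,
\begin{equation}\label{eq:profile}
  (4r^2)^yp(y)-p(0)=\frac{3\eps}4\,\psi(y)+o(\eps),\qquad
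  \psi(y)=\sum_{j\in\Z}\bigl(f(2^{j-y})-f(2^j)\bigr).
\end{equation}

We have $\psi(0)=0$, and the sum telescopes to $\psi(1)=-1$. Since $p(1)=p(0)$ and $4r^2=(1-\eps)^2$, taking $y=1$ shows that $p(0)\to3/8$. Dividing \eqref{eq:profile} by $(4r^2)^y=1-2\eps y+O(\eps^2)$ then yields
\[
  p(y)=p(0)+\frac{3\eps}4\bigl(y+\psi(y)\bigr)+o(\eps).
\]

The function $f$ is the distribution function of $\tau/\rho_0$, where $\tau$ is independent of $\rho_0$ and has density $2(1-u)$ on $[0,1]$. For $\sigma=2^{j-y}$, we have $\sigma^s=e^{-2\pi iky}$. Integration by parts therefore gives
\[
  2\pi ik\int_0^1\bigl(y+\psi(y)\bigr)e^{-2\pi iky}\dd y
  =-\int_0^\infty\sigma^s\dd f(\sigma)
  =-\frac{2\,\bbE\rho_0^{-s}}{(s+1)(s+2)}.
\]
As $s$ is purely imaginary, $|\bbE\rho_0^{-s}|=|\bbE\rho^s|$. Finally, $|\widehat p(k)|=\eps^{2-D}|\widehat P_\theta(k)|$, and $\eps^{2-D}\to1$ because $2-D=O(\eps)$. This proves the limit formula. The limit is positive by Lemma~\ref{lem:mellin}.
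\end{proof}

\section{Oscillations and poles}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:heat}]
The expansion is Proposition~\ref{prop:expansion}. Fix $k\neq0$. By Theorem~\ref{thm:amplitude}, there is $\theta_1\in(0,\pi/2)$ such that $\widehat P_\theta(k)\neq0$ for $\theta_1<\theta<\pi/2$. By Theorem~\ref{thm:dichotomy}, the zeros cannot accumulate in $\Theta$. There are thus only finitely many in the compact interval $[0,\theta_1]$.
\end{proof}

In the last two proofs, $P=P_r$ is the periodic function of the trace case.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $Z(t)=t\int_0^\infty e^{-\lambda t}N(\lambda)\dd\lambda$, we have
\[
  t^{D/2-1}E(t)=4\pi\int_0^\infty e^{-u}u^{D/2}\,\mathcal R(u/t)\dd u.
\]
Letting $t\downarrow0$ and using \eqref{eq:expansion} gives
\[
  \liminf_{\lambda\to\infty}\mathcal R(\lambda)\leq\frac{\min P}{4\pi\Gamma(1+D/2)}
  \leq\frac{\max P}{4\pi\Gamma(1+D/2)}\leq\limsup_{\lambda\to\infty}\mathcal R(\lambda).
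\]
The middle inequality is strict whenever $\widehat P(1)\neq0$. By Theorem~\ref{thm:heat}, this holds for all but finitely many $r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poles}]
For $\operatorname{Re}s>1$, we have $\Gamma(s)\zeta_\Omega(s)=\int_0^\infty t^{s-1}Z(t)\dd t$. Insert \eqref{eq:expansion} for $t\leq1$, substitute $t=r^{2x}$ and sum over periods. Up to an entire function, $4\pi\Gamma(s)\zeta_\Omega(s)$ equals
\[
  \frac{|\Omega|}{s-1}
  -\frac{2\log(1/r)}{1-r^{2s-D}}\int_0^1r^{(2s-D)x}P(x)\dd x
  -\frac{2\log(1/r)}{1-r^{2s}}\int_0^1r^{2sx}Q_r(x)\dd x.
\]
This is meromorphic on $\bbC$. At $s=D/2+\pi ik/\log(1/r)$, it has at most a simple pole, with residue $-\widehat P(k)$. The claims follow from Theorem~\ref{thm:heat}.
\end{proof}

\end{document}
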